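# Limiting velocity and superdiffusive fluctuations for the planar random walk that avoids its convex hull

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the rancher process of Angel, Benjamini and Virág, a walk $(X_n)$ on $\mathbb R^2$ whose steps are isotropic except that they may not enter the convex hull of the past. We prove that $X_n/n$ converges almost surely, at a polynomial rate, to a vector with deterministic positive length and uniformly random direction. This settles their conjectures on the speed and the limiting direction, and it holds for every bounded isotropic step law. For unit steps we also show that the hull has width at least $n^{2/3}$, up to logarithmic factors, so the transverse fluctuations are superdiffusive. The conjectured exponent $3/4$ remains open. The proofs rest on a decomposition of the process into a symmetric random walk and a residual which, given that walk, is monotone in the shape of the hull.

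## 1 Introduction

For a sum of i.i.d. random vectors with non-zero mean, the strong law gives both a speed and a limiting direction. For a walk that interacts with its own past, the usual substitute is a regeneration structure. In this paper we treat a walk that has no evident regeneration times, because arbitrarily old parts of its path keep affecting its steps.

The *rancher* of Angel, Benjamini and Virág [1] moves in the plane by unit steps. Each step is uniform among those that do not enter the interior of the convex hull of the earlier positions. It was conjectured in [1] that the walk has a deterministic speed, that its direction converges, and that its hull at time $n$ has width $n^{3/4+o(1)}$.

We prove two things: (i) the speed and the limiting direction exist, with a polynomial rate of convergence; (ii) the width is at least $n^{2/3-o(1)}$.

We briefly review what was known. It was shown in [1] that $\limsup\|X_n\|/n>0$. Zerner [9] improved this to $\liminf\|X_n\|/n>0$, with a large deviation bound. Comets, Menshikov and Wade [4] obtained a speed and a direction, by a renewal argument, for a walk that avoids only the hull of the origin and a fixed number of recent positions. They list the case of full memory as open. As far as we know, neither convergence statement has been proved for the rancher itself, nor has any superdiffusive lower bound. The kinetic prudent walk [2], a lattice relative, shows that linear escape need not come with a limiting direction. See [5] for related models.

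Our use of symmetry at every scale draws on work of MacPhee, Menshikov and Wade [8] on Markov chains with asymptotically zero drift. They split the chain into an i.i.d. symmetric walk and a residual, and estimate the residual conditionally on the path of the symmetric walk. The symmetric part then gives a probability, uniform in the scale, of passing from one cone to a neighbouring one. They also obtain limiting directions from confinement in narrow cones.

The theorems of [8] do not apply to the rancher, whose transverse drift is of order one and depends on the whole past. We rely instead on a pathwise monotonicity. The recursion behind this monotonicity is a variant of Lindley's recursion for a queue [6], whose order-preserving property was exploited by Loynes [7]. For (ii) we use a perturbation that is small in total variation, a general approach to fluctuation lower bounds developed by Chatterjee [3].

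The next section defines the model and states the results, followed by examples, open problems and a plan of the proofs.

## 2 Model, results, and discussion

### 2.1 Description of the model

Write $\|\cdot\|$ for the Euclidean norm and $\mathbf e_\theta:=(\cos\theta,\sin\theta)$. Let $\xi$ be a random vector in $\mathbb R^2$ satisfying the following.

* **(A1)** The law of $\xi$ is invariant under rotations.
* **(A2)** $0<\|\xi\|\le1$ a.s.

Set $X_0:=0$ and $K_n:=\operatorname{conv}\{X_0,\dots,X_n\}$. Given $X_0,\dots,X_n$, the increment $X_{n+1}-X_n$ has the law of $\xi$ conditioned on the event that the segment from $X_n$ to $X_n+\xi$ misses the interior of $K_n$. Since $X_n$ lies on the boundary of $K_n$, this event has probability at least $1/2$.

As in [1], the *width* $w_n$ is the largest distance of a point of $K_n$ from the line through $0$ and $X_n$.

### 2.2 Main results

Our first result gives the speed and the direction.

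**Theorem 2.1.** *Suppose that (A1) and (A2) hold. There exist constants $v>0$ and $\varepsilon>0$, and a uniformly distributed unit vector $\mathbf e_\Phi$, such that, a.s.,*
$$X_n=vn\,\mathbf e_\Phi+O(n^{1-\varepsilon}).$$
*In particular $\|X_n\|/n\to v$, $X_n/\|X_n\|\to\mathbf e_\Phi$, and $w_n=O(n^{1-\varepsilon})$, a.s.*

Our second result shows that the error term is not of diffusive order.

**Theorem 2.2.** *Suppose that $\xi$ is uniform on the unit circle. There is a constant $C<\infty$ such that, a.s., for all large $n$, every strip containing $K_n$ has width at least $n^{2/3}(\log n)^{-C}$.*

### 2.3 Examples and comments

**Example 1: Steps on the circle.** This is the model of [1, 9]. The two theorems give, a.s.,
$$\frac23\le\liminf_{n\to\infty}\frac{\log w_n}{\log n}\le\limsup_{n\to\infty}\frac{\log w_n}{\log n}\le1-\varepsilon .$$
Simulations in [1] suggest $v\approx0.314$.

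**Example 2: Steps in the disc.** If $\xi$ is uniform on the unit disc, we obtain the planar, infinite-memory version of the walk in [4]. Theorem 2.1 proves the ballisticity conjectured there in this case.

### 2.4 Open problems and further remarks

We do not prove either half of the conjecture $w_n=n^{3/4+o(1)}$. The value of $\varepsilon$ given by our proof is small, and we have not optimized it. Our comparison principle uses the ordering of directions in the plane, so dimensions $d\ge3$ remain open.

### 2.5 Paper outline

Section 3 sets up the decomposition and the comparison principle. Theorems 2.1 and 2.2 are proved in Sections 4 and 5, each of which begins with an overview. Constants $c,C\in(0,\infty)$ may depend on the law of $\xi$ and may change from line to line.

## 3 Preliminaries

### 3.1 Decomposition

Angles are real numbers and are not reduced modulo $2\pi$. Put
$$\mathcal W(a,b):=\{r\mathbf e_\theta:r\ge0,\ a\le\theta\le b\},\qquad \ell_\mu(x):=\mathbf e_{\mu+\pi/2}\cdot x,$$
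so that $\ell_\mu(r\mathbf e_\theta)=r\sin(\theta-\mu)$.

A *state* is a triple $S=(A,a,b)$, where $A$ is a closed convex set containing $0$, $a\le b\le a+\pi$, and $\mathcal W(a,b)$ is the smallest closed cone containing $A$. The set $A$ represents the displacements from points of the hull to the walker. Each non-zero $z\in A$ has an argument $\arg z\in[a,b]$. We will often use the observation that
$$A\subseteq\mathcal W(\beta-\pi,\beta)\ \text{ and }\ [a,b]\cap(\beta-\pi,\beta)\ne\emptyset\quad\Longrightarrow\quad[a,b]\subseteq[\beta-\pi,\beta].\tag{3.1}$$

The state *accepts* a proposed step $\xi$, *with argument* $\theta$, if $\xi=\|\xi\|\mathbf e_\theta$ with $\theta\in(b-\pi,a+\pi)$. Otherwise $-\xi\in\mathcal W(a,b)$, the proposal is *rejected*, and nothing changes.

On acceptance the walker moves by $\xi$, and $A$ becomes the closed convex hull $A^+$ of $(A+\xi)\cup\{0\}$. Every point of $[a,b]$ is at distance less than $\pi$ from $\theta$. So for $z\in A$ the point $z+\xi$ is non-zero and has an argument between $\arg z$ and $\theta$ (equal to $\theta$ if $z=0$), which depends continuously on $z$. Let $[a^+,b^+]$ be the closure of the set of these arguments. Then $(A^+,a^+,b^+)$ is a state, and
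$$\min(a,\theta)\le a^+\le\theta\le b^+\le\max(b,\theta).\tag{3.2}$$
If $A$ contains the ray $\mathcal W(\mu,\mu)$, with $\mu\in[a,b]$, then so does $A^+$, and $\mu\in[a^+,b^+]$.

Let $\xi_1,\xi_2,\dots$ be independent copies of $\xi$, generating the filtration $(\mathcal F_t)$. Offering these proposals in turn to an initial state gives a walk with states $(A_t,a_t,b_t)$ and increments $\Delta_t\in\{0,\xi_{t+1}\}$. Since $\mathbb E\xi=0$, integration over the rejected arc gives
$$\mathbb E[\Delta_t\mid\mathcal F_t]=\kappa\sin\Big(\frac{b_t-a_t}2\Big)\mathbf e_{(a_t+b_t)/2},\qquad\mathbb P[\Delta_t\ne0\mid\mathcal F_t]=1-\frac{b_t-a_t}{2\pi},\tag{3.3}$$
where $\kappa:=\mathbb E\|\xi\|/\pi$. We mainly use two such walks.

The *lazy rancher* $Z$ has $Z_0=0$, $Z_1=\xi_1$, and $A_1$ equal to the segment $[0,\xi_1]$. Then $A_t=Z_t-\operatorname{conv}\{Z_0,\dots,Z_t\}$, and we may take $Z_t=X_{N_t}$, where $N_t$ counts the accepted proposals. (A rejection construction of the rancher also appears in [9].) Thus
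$$Z_t=\sum_{s=1}^t\xi_s-\sum_{s=1}^t\xi_s\mathbf 1\{\xi_s\text{ is rejected}\},$$
which is our decomposition into a symmetric walk and a residual. Let $\varphi_t\in[a_t,b_t]$ be the argument of the point $Z_t\in A_t$. Then $|\varphi_{t+1}-\varphi_t|<\pi$ is the angle between $Z_t$ and $Z_{t+1}$.

For $\alpha<\beta<\alpha+\pi$, the *$(\alpha,\beta)$-wedge walk* starts at $0$ in the state $(\mathcal W(\alpha,\beta),\alpha,\beta)$. It has $a_t\le\alpha$ and $b_t\ge\beta$ for all $t$. Its law is invariant under reflection in the bisector of the wedge.

### 3.2 A comparison principle

We now compare walks that have the same symmetric part. For a state and $\mu\in\mathbb R$, define
$$Q(\mu):=0\vee\sup\{\ell_\mu(z):\arg z\ge\mu\},\qquad P(\mu):=0\vee\sup\{-\ell_\mu(z):\arg z\le\mu\},$$
where $z$ ranges over $A\setminus\{0\}$ and the value $\infty$ is allowed. The function $Q$ is positive on $[a,b)$ and zero on $[b,\infty)$. The function $P$ is zero on $(-\infty,a]$ and positive on $(a,b]$.

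**Lemma 3.1.** *If $\xi$ is accepted with argument $\theta$, then the new state has*
$$\begin{aligned}Q^+(\mu)&=\max\{Q(\mu)+\ell_\mu(\xi),0\}\,\mathbf 1\{\mu<\theta+\pi\}&&(\mu\ge a),\\ P^+(\mu)&=\max\{P(\mu)-\ell_\mu(\xi),0\}\,\mathbf 1\{\mu>\theta-\pi\}&&(\mu\le b).\end{aligned}$$

**Proof.** By reflection it suffices to treat $Q$. If $\mu\ge\max(b,\theta)$, both sides vanish, by (3.2). If $a\le\mu<\max(b,\theta)$, then $\mu<\theta+\pi$, and $a,b,\theta,a^+,b^+$ all lie in $[\mu-\pi,\mu+\pi]$. Points with argument below $\mu$ therefore have $\ell_\mu\le0$. So $Q(\mu)=\sup_A\ell_\mu$ and $Q^+(\mu)=\sup_{A^+}\ell_\mu$, which gives the formula. ∎

Fix $\alpha<\beta<\alpha+\pi$. For two states, write $S\preceq S'$ if
$$Q(\mu)\le Q'(\mu)\ \text{ for all }\mu\ge\beta,\qquad P(\mu)\ge P'(\mu)\ \text{ for all }\mu\le\alpha .$$
This holds in particular if $b\le\beta$ and $S'$ is the initial state of the $(\alpha,\beta)$-wedge walk. Call a proposal *harmful* if $S$ accepts it with argument $\theta\ge\alpha+\pi$. This is possible only if $a>\alpha$.

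**Lemma 3.2.** *Suppose that $S\preceq S'$, that $a\le\beta$ and $b\ge\alpha$, and that $[\alpha,\beta]\subseteq[a',b']$. Then*
$$b\le b',\qquad\min(a,\alpha)\le a'.\tag{3.4}$$
*Offer both states the same proposal $\xi$, and suppose it is not harmful. Then the new states are again ordered, and the increments satisfy, for $\lambda\in[\alpha,\beta]$,*
$$\ell_\lambda(\Delta)\le\ell_\lambda(\Delta')+(\beta-\alpha)\mathbf 1\{b<\lambda,\ \xi\in\pm\mathcal W(\alpha,\beta)\}.\tag{3.5}$$

**Proof.** We have $Q(b')\le Q'(b')=0$ and $b'\ge a$, so $b\le b'$. For $\mu=\min(a,\alpha)$ we have $P'(\mu)\le P(\mu)=0$ and $\mu\le b'$, so $\mu\le a'$. This proves (3.4). If both states reject $\xi$, there is nothing more to show. Three cases remain, and in each we use Lemma 3.1.

*Both accept.* Both arguments lie in $(\alpha-\pi,\alpha+\pi)$, so they coincide. The same non-decreasing map is then applied to $Q(\mu)$ and $Q'(\mu)$, and likewise to $P(\mu)$ and $P'(\mu)$. Also $\Delta=\Delta'$.

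*Only $S$ accepts*, with argument $\theta$. Then $\theta<\min(a,\alpha)+\pi\le a'+\pi$. Since $S'$ rejects, we must have $\theta\le b'-\pi$. Hence
$$\theta\le a'\le\alpha\le b<\theta+\pi .$$
Note that $\ell_\mu(\xi)\le0$ for $\mu\in[\theta,\theta+\pi]$. So for $\mu\ge\beta$, $Q(\mu)$ either does not increase or is reset to zero. For $\mu\in[\theta,\alpha]$, $P(\mu)$ does not decrease, and for $\mu<\theta$ we have $P'(\mu)=0$. Thus the order is preserved. Moreover $\ell_\lambda(\xi)\le0$ unless $\theta+\pi<\lambda$. In that event $b<\lambda$, $-\xi\in\mathcal W(\alpha,\beta)$, and $\ell_\lambda(\xi)\le\beta-\alpha$.

*Only $S'$ accepts*, with argument $\theta$. Then $\theta>b'-\pi\ge b-\pi$. Since $S$ rejects, we must have $\theta\ge a+\pi$. Hence
$$\theta-\pi<\alpha\le b\le\theta .$$
Note that $\ell_\mu(\xi)\ge0$ for $\mu\in[\theta-\pi,\theta]$. So for $\mu\le\alpha$, $P'(\mu)$ either does not increase or is reset to zero. For $\beta\le\mu\le\theta$, $Q'(\mu)$ does not decrease, and for $\mu>\theta$ we have $Q(\mu)=0$. Thus the order is preserved. Moreover $\ell_\lambda(\xi)\ge0$ unless $\theta<\lambda$. In that event $b<\lambda$, $\xi\in\mathcal W(\alpha,\beta)$, and $-\ell_\lambda(\xi)\le\beta-\alpha$. ∎

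No proposal is harmful when $a\le\alpha$, so induction gives the following pathwise statement.

**Lemma 3.3.** *Drive a walk and an $(\alpha,\beta)$-wedge walk (denoted by primes) with the same proposals. Suppose that $S_s\preceq S_s'$, and that $\alpha\in[a_t,b_t]$ for $s\le t<T$. Then for $s\le t<T$,*
$$a_t\le a_t',\qquad b_t\le b_t',\qquad\ell_\lambda(\Delta_t)\le\ell_\lambda(\Delta'_t)\quad\text{for }\alpha\le\lambda\le\min(\beta,b_t).$$

## 4 Limiting velocity: proof of Theorem 2.1

### 4.1 Outline of the proof

We first show that a wedge walk of opening $\gamma$ stays in a strictly smaller cone, up to an error polynomial in $1/\gamma$. For wide wedges this is a drift computation. To reach narrow wedges we pass repeatedly from a wedge to a slightly narrower neighbour. Comparison loses a constant at each passage, and symmetry recovers it through an event of probability at least $1/2$, whatever the scale.

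Suppose next that the rancher falls behind its record in some direction. Until it catches up, it can be compared with a wedge walk, with one side of the wedge supplied by the record and the other by the origin. So it catches up quickly. This makes the hull thin and gives the limiting direction. Finally, we obtain the speed by placing the rancher between two wedge walks whose laws differ by a small rotation.

### 4.2 Confinement in cones

Let $Y$ be the $(0,\gamma)$-wedge walk, with $\gamma\in(0,\pi)$. Put $y:=\ell_0$ and $u:=-\ell_\gamma$. These are the signed distances to the two sides of the wedge, and reflection in the bisector exchanges them.

The direction $\psi=(a_t+b_t)/2$ of the drift lies in $[\gamma-\pi/2,\pi/2]$. Since $(u+y)(\mathbf e_\psi)=2\sin(\gamma/2)\cos(\psi-\gamma/2)$, (3.3) gives
$$\mathbb E[(u+y)(\Delta_t)\mid\mathcal F_t]\ge2\kappa\sin^3(\gamma/2).\tag{4.1}$$
Define
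$$M_k(\gamma):=\sup_{t\ge0}\,(y-ku)(Y_t),\qquad\rho_k(\gamma):=\inf\{R>0:\mathbb E\,e^{M_k(\gamma)/R}\le2\}.$$

**Lemma 4.1.** *For every $\gamma\in(0,\pi)$, $\rho_3(\gamma)\le700\,(1+\rho_4(\gamma))$.*

**Proof.** Suppose that $R:=1+\rho_4(\gamma)<\infty$, and set $x:=10R$ and $s:=1/(100R)$. Let $\tau_0:=0$, and let $\tau_{i+1}$ be the first $t>\tau_i$ with $u(Y_t)\ge u(Y_{\tau_i})+x$. These times are finite, because $5u(Y_t)\ge(u+y)(Y_t)-M_4(\gamma)\to\infty$ by (4.1).

At time $\tau_i$ the process $u(Y)$ is at its running maximum. So $u\ge0$ on $A_{\tau_i}$, and $b_{\tau_i}=\gamma$ by (3.1). Let $Y'$ be a new $(0,\gamma)$-wedge walk, driven by the proposals after time $\tau_i$, and let $M':=\sup_t(y-4u)(Y'_t)$. Both are independent of $\mathcal F_{\tau_i}$. Write $D_t:=Y_{\tau_i+t}-Y_{\tau_i}$. Lemma 3.3, with $\lambda=0$ and $\lambda=\gamma$, gives
$$y(D_t)\le y(Y_t'),\qquad u(D_t)\ge u(Y_t').$$
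For $t\le\tau_{i+1}-\tau_i$ we have $u(D_t)\le x+1$, and therefore
$$(y-3u)(D_t)\le M'+x+1.\tag{4.2}$$

Let $G$ be the event that $u(Y')$ reaches $[x,\infty)$ no later than $y(Y')$ does. By symmetry $\mathbb P[G]\ge1/2$. On $G$, at $t=\tau_{i+1}-\tau_i$, we have $y(D_t)\le x+1$ and $u(D_t)\ge x$. Together with (4.2) this shows that
$$\eta_i:=(y-3u)(Y_{\tau_{i+1}}-Y_{\tau_i})\le1+M'+x-3x\mathbf 1_G .$$
Now $\mathbb E\,e^{(1+M')/R}\le2e$. By the Cauchy–Schwarz and Jensen inequalities,
$$\mathbb E[e^{s\eta_i}\mid\mathcal F_{\tau_i}]^2\le(2e)^{1/50}\cdot\tfrac12\big(e^{1/5}+e^{-2/5}\big)<0.98 .$$
Summing over $i$ and using (4.2) again, we obtain
$$\mathbb E\,e^{sM_3(\gamma)}\le\sum_{i\ge0}(0.99)^i\,e^{1/10}(2e)^{1/100}<2^7 .$$
Jensen's inequality now gives $\rho_3(\gamma)\le7/s=700R$. ∎

**Lemma 4.2.** *There is $q<\infty$ such that $\rho_3(\gamma)\le C\gamma^{-q}$ for all $\gamma\in(0,\pi)$.*

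**Proof.** First let $\gamma\ge2\pi/3$. Then $\gamma-\psi\in[\pi/6,\pi/2]$, so
$$(y-3u)(\mathbf e_\psi)=\sin\psi-3\sin(\gamma-\psi)\le-\tfrac12 .$$
By (3.3), $(y-3u)(Y_t)$ has bounded increments and drift at most $-c$. So $\exp\{s(y-3u)(Y_t)\}$ is a supermartingale for a fixed small $s>0$, and the maximal inequality gives $\rho_3(\gamma)\le C$.

Now let $\gamma<2\pi/3$. Write $\mathbf e_0+4\mathbf e_\gamma=N\mathbf e_\lambda$, with $\lambda\in(\gamma/2,\gamma)$ and $0<N\le5$. Then $\gamma=\lambda+\arcsin(\frac14\sin\lambda)$. Define
$$\tilde\gamma:=\lambda+\arcsin(\tfrac13\sin\lambda),$$
so that $\mathbf e_0+3\mathbf e_{\tilde\gamma}=\tilde N\mathbf e_\lambda$ with $\tilde N\ge2$. We have $\tilde\gamma<\pi$ and $\tilde\gamma-\gamma\ge\frac1{12}\sin\lambda\ge c\gamma$.

Let $\tilde Y$ be the $(0,\tilde\gamma)$-wedge walk with the same proposals as $Y$. Lemma 3.3 gives $\ell_\lambda(Y_t)\le\ell_\lambda(\tilde Y_t)$ for all $t$. Hence
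$$M_4(\gamma)=N\sup_t\ell_\lambda(Y_t)\le\frac N{\tilde N}M_3(\tilde\gamma)\le\frac52M_3(\tilde\gamma).$$
By Lemma 4.1, $1+\rho_3(\gamma)\le1750\,(1+\rho_3(\tilde\gamma))$. At most $C\log(\pi/\gamma)$ iterations of $\gamma\mapsto\tilde\gamma$ lead into $[2\pi/3,\pi)$, and the result follows. ∎

**Lemma 4.3.** *There is $p\ge1$ such that the $(\beta-\gamma,\beta)$-wedge walk $Y$ satisfies*
$$\mathbb P[\ell_\beta(Y_m)\ge0]\le C\exp(-c\gamma^pm)\qquad(\beta\in\mathbb R,\ \gamma\in(0,\pi),\ m\ge1).$$

**Proof.** Rotate so that $\beta=\gamma$. If $u(Y_m)\le0$, then $(u+y)(Y_m)\le M_3(\gamma)$. So either $(u+y)(Y_m)\le\kappa m\sin^3(\gamma/2)$ or $M_3(\gamma)\ge\kappa m\sin^3(\gamma/2)$. The first event has probability at most $\exp(-c\gamma^6m)$, by (4.1) and Azuma's inequality. The second has probability at most $2\exp(-c\gamma^{3+q}m)$, by Lemma 4.2. ∎

### 4.3 Record-time estimates

We return to the lazy rancher. For a unit vector $\mathbf e$, call $s$ an *$\mathbf e$-record* if $\mathbf e\cdot Z_s=\max_{r\le s}\mathbf e\cdot Z_r$.

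**Lemma 4.4.** *Let $s$ be a finite stopping time and $\mathbf e$ an $\mathcal F_s$-measurable unit vector. Let $\gamma\in(0,\pi/2)$ and $m\ge1$. On the event that $s$ is an $\mathbf e$-record and $\mathbf e\cdot Z_s\ge\|Z_s\|\sin\gamma+2m$,*
$$\mathbb P[\text{there is no }\mathbf e\text{-record in }(s,s+m]\mid\mathcal F_s]\le C\exp(-c\gamma^pm).$$

**Proof.** Write $\mathbf e=\mathbf e_{\beta-\pi/2}$, choosing $\beta$ so that $\varphi_s\in(\beta-\pi,\beta)$. Then $\mathbf e\cdot x=-\ell_\beta(x)$, and $[a_s,b_s]\subseteq[\beta-\pi,\beta]$ by (3.1). For $t\in[s,s+m]$ we have $\mathbf e\cdot Z_t\ge\|Z_t\|\sin\gamma$. Since $\varphi$ changes by less than $\pi$ at each step, it follows that
$$\varphi_t\in[\beta-\pi+\gamma,\beta-\gamma]\qquad(s\le t\le s+m).\tag{4.3}$$

Suppose that there is no $\mathbf e$-record in $(s,s+m]$. At each time $t$ in this interval, exactly one of $b_t>\beta$ and $a_t<\beta-\pi$ holds. The alternative cannot switch: if $b_t>\beta$, then $a_{t+1}\ge b_t-\pi>\beta-\pi$ by (3.2), and symmetrically. By reflection, it suffices to bound the probability that there is no record and $b_t>\beta$ throughout $(s,s+m]$.

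Set $\alpha:=\beta-\gamma$, and start an $(\alpha,\beta)$-wedge walk $Y$ at time $s$. By (4.3), $a_t\le\alpha$ on $[s,s+m]$. On the event in question, $Z$ accepts $\xi_{s+1}$ with an argument in $(\beta,\alpha+\pi)$, so $Y$ accepts it with the same argument. By Lemma 3.1, at time $s+1$ we have $Q=Q'$ on $[\beta,\infty)$. By (3.2), $P'=0$ on $(-\infty,\alpha]$ at that time.

Thus Lemma 3.3 applies from time $s+1$, with $\lambda=\beta$, and gives
$$0<\ell_\beta(Z_{s+m}-Z_s)\le\ell_\beta(Y_m).$$
Lemma 4.3 completes the proof. ∎

For unit steps the next lemma follows from Zerner's theorem [9]. We give a proof for all our step laws; like his, it uses ladder times.

**Lemma 4.5.** *There is $c>0$ such that, a.s., $\|Z_t\|\ge ct$ for all large $t$.*

**Proof.** Choose $r_0>0$ with $\mathbb P[\mathbf e\cdot\xi\ge r_0]\ge1/4$ for unit vectors $\mathbf e$. At an $\mathbf e$-record, any proposal with $\mathbf e\cdot\xi>0$ is accepted and creates another $\mathbf e$-record. Every time is a record in some direction. So from any history, the walk moves a distance at least $jr_0$ in the next $j$ steps with probability at least $4^{-j}$. Hence $Z$ is a.s. unbounded.

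Let $s_1<s_2<\cdots$ be the times $t\ge1$ at which $\|Z_t\|=\max_{r\le t}\|Z_r\|$. Each $s_k$ is a record in the direction of $Z_{s_k}$. So $\|Z_{s_{k+1}}\|\ge\|Z_{s_k}\|+r_0$ with conditional probability at least $1/4$, and $\|Z_{s_k}\|\ge r_0k/5$ for all large $k$.

Lemma 4.4 with $\gamma=\pi/6$ gives
$$\mathbb P[s_{k+1}-s_k>m\mid\mathcal F_{s_k}]\le Ce^{-cm}\quad\text{on }\{\|Z_{s_k}\|\ge4m\}.$$
By the conditional Borel–Cantelli lemma, $s_{k+1}-s_k\le\|Z_{s_k}\|/4$ for all large $k$. Truncated at this level, the gaps have uniformly exponential conditional tails. Hence $s_{k+1}-s_k=O(\log k)$, and the martingale strong law gives $s_k\le Ck$ for all large $k$. The lemma follows. ∎

### 4.4 Limiting direction

Set $\varepsilon_0:=1/(16p)$.

**Lemma 4.6.** *Almost surely, the following holds for all large $n$, with $k:=\lceil n^{1/8}\rceil$. If $\mathbf e\in\{\mathbf e_{2\pi j/n}:1\le j\le n\}$, $t\le n$, and $\max_{r\le t}\mathbf e\cdot Z_r\ge3n^{1-\varepsilon_0}$, then there is an $\mathbf e$-record in $(t-k,t]$.*

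**Proof.** If this fails, the last $\mathbf e$-record $s\le t$ satisfies the hypothesis of Lemma 4.4 with $\gamma=n^{-\varepsilon_0}$ and $m=k$, and no record follows within $k$ steps. Summing over $\mathbf e$ and over deterministic $s\le n$, this has probability at most $Cn^2\exp(-cn^{1/16})$, which is summable. ∎

Let $\mathbf e$ be a unit vector orthogonal to $Z_n$, and choose $\mathbf e'$ from the set in Lemma 4.6 with $\|\mathbf e-\mathbf e'\|\le\pi/n$. For large $n$, the quantity $\max_{r\le n}\mathbf e'\cdot Z_r$ is either less than $3n^{1-\varepsilon_0}$ or at most $\mathbf e'\cdot Z_n+k\le\pi+k$. Therefore
$$\max_{r\le n}|\ell_{\varphi_n}(Z_r)|\le4n^{1-\varepsilon_0}.$$
With Lemma 4.5, this gives $|\sin(\varphi_t-\varphi_n)|\le Cn^{-\varepsilon_0}$ for $t\in[n/2,n]$. On this interval $\varphi$ changes by $O(1/n)$ at each step, so in fact $|\varphi_t-\varphi_n|\le Cn^{-\varepsilon_0}$. Summing over dyadic scales, we find a random $\Phi$ such that
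$$\varphi_t=\Phi+O(t^{-\varepsilon_0})\quad\text{a.s.}\tag{4.4}$$

### 4.5 Limiting speed

Set $\varepsilon:=\varepsilon_0/3$.

**Lemma 4.7.** *For each Lipschitz function $f:[-\pi,\pi]^2\to\mathbb R$ there is a constant $\bar f$ such that, a.s.,*
$$F_n:=\sum_{1\le t<n}f(a_t-\varphi_t,b_t-\varphi_t)=\bar fn+O(n^{1-\varepsilon}).$$

**Proof.** We may suppose that $|f|\le1$ and that $f$ is $1$-Lipschitz in each variable. Fix $n$, and put
$$\delta:=n^{-\varepsilon},\qquad k:=\lceil n^{1/8}\rceil,\qquad m:=\lceil n^{1/4}\rceil .$$
Let $f_n$ be the expected average of $f(a,b)$ over the first $m$ states of the $(0,\delta)$-wedge walk. We work with the blocks $[s,s+m)$, where $s$ is a multiple of $m$ in $[\delta n,n-m]$. Within a block we measure angles so that $\varphi_s=0$.

*Adding a ray.* At time $s$, start a walk $Z^*$ from the state $(A_s+\mathcal W(0,0),a_s,b_s)$, with the same proposals as $Z$. Then $0\in[a_t^*,b_t^*]$ for all $t\ge s$. As long as the two walks have taken the same steps, $A_t^*=A_t+\mathcal W(0,0)$ and
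$$a_t^*=\min(a_t,0),\qquad b_t^*=\max(b_t,0).\tag{4.5}$$
If $\|Z_s\|\ge n^{3/4}$, then $|\varphi_t|\le Cn^{-1/2}$ throughout the block. As $\varphi_t\in[a_t,b_t]$, the two intervals in (4.5) then differ by at most $Cn^{-1/2}$.

Call the block *bad* if $\|Z_s\|\ge n^{3/4}$ and the walks separate during it. Given $\mathcal F_s$, this has probability at most $Cn^{-1/4}$. By Azuma's inequality and Borel–Cantelli, a.s. for large $n$ there are at most $Cn^{1/2}$ bad blocks.

*Two wedge walks.* Let $\sigma^+$ be the first $t\ge s$ with $b_t^*\le\delta$, and $\sigma^-$ the first $t\ge s$ with $a_t^*\ge-\delta$, both capped at $s+k$. Start a $(0,\delta)$-wedge walk at time $\sigma^+$ and a $(-\delta,0)$-wedge walk at time $\sigma^-$, again with the same proposals. Denote their intervals at time $t$ by $[a_t^\pm,b_t^\pm]$, and put
$$U_s:=\sum_{t=\sigma^+}^{\sigma^++m-1}f(a_t^+,b_t^+),\qquad D_s:=\sum_{t=\sigma^+}^{\sigma^++m-1}(a_t^++b_t^+)-\sum_{t=\sigma^-}^{\sigma^-+m-1}(a_t^-+b_t^-).$$
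These variables are $\mathcal F_{s+2m}$-measurable and bounded by $Cm$. The laws of the two wedge walks differ by a rotation through $\delta$, so
$$\mathbb E[U_s\mid\mathcal F_s]=mf_n,\qquad\mathbb E[D_s\mid\mathcal F_s]=2\delta m.$$
Apply Azuma's inequality separately to the even and the odd blocks. Almost surely, for large $n$, all partial sums over blocks of $U_s-mf_n$ and of $D_s-2\delta m$ are at most $n^{3/4}$ in absolute value.

*Comparison.* Take $n$ so large that Lemmas 4.5 and 4.6 apply. Then $\|Z_s\|\ge c\delta n\ge n^{3/4}$ in every block. Consider a block that is not bad. Choose $\mathbf e=\mathbf e_{\beta-\pi/2}$ from the set in Lemma 4.6 with $\beta\in[\delta/2,\delta]$. Since $\mathbf e\cdot Z_s\ge c\delta^2n\ge3n^{1-\varepsilon_0}$, there is an $\mathbf e$-record $t\in(s,s+k]$. At that time $b_t^*\le\delta$, by (3.1) and (4.5). Hence $b^*_{\sigma^+}\le\delta$, and similarly $a^*_{\sigma^-}\ge-\delta$.

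Lemma 3.3 and its reflection now give
$$a_t^-\le a_t^*\le a_t^+,\qquad b_t^-\le b_t^*\le b_t^+\qquad(t\ge s+k).$$
It follows that
$$\Big|\sum_{t=s}^{s+m-1}f(a_t-\varphi_t,b_t-\varphi_t)-U_s\Big|\le D_s+Ck.$$
For a bad block the same bound holds with an extra term $Cm$. Summing over blocks, a.s. for large $n$,
$$\max_{t\le n}|F_t-tf_n|\le C\big(\delta n+nk/m+n^{3/4}\big)\le Cn^{1-\varepsilon}.$$

Apply this for $n$ and for $2n$, both at $t=n$. We find that the deterministic numbers $f_n$ satisfy $|f_{2n}-f_n|\le Cn^{-\varepsilon}$ for large $n$. So $f_{2^j}=\bar f+O(2^{-j\varepsilon})$ for some $\bar f$, and the lemma follows. ∎

**Proof of Theorem 2.1.** By Lemma 4.5,
$$\|Z_{t+1}\|-\|Z_t\|=\mathbf e_{\varphi_t}\cdot\Delta_t+O(1/t).$$
By (3.3), the conditional means of $\mathbf e_{\varphi_t}\cdot\Delta_t$ and of $N_{t+1}-N_t$ are Lipschitz functions of $(a_t-\varphi_t,b_t-\varphi_t)$. The associated martingales have bounded increments, so they are $O(t^{2/3})$ a.s. Lemma 4.7 and (4.4) therefore give constants $v_1,v_2$ such that, a.s.,
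$$Z_t=v_1t\,\mathbf e_\Phi+O(t^{1-\varepsilon}),\qquad N_t=v_2t+O(t^{1-\varepsilon}).\tag{4.6}$$
Here $v_1>0$ by Lemma 4.5, and $v_2\ge1/2$. Since $Z_t=X_{N_t}$, the theorem follows with $v:=v_1/v_2$. The vector $\mathbf e_\Phi$ is uniform by rotation invariance. ∎

## 5 Superdiffusive width: proof of Theorem 2.2

### 5.1 Overview and notation

In this section $\xi$ is uniform on the unit circle. With $v_1$ as in (4.6), set
$$L:=52,\qquad\eta:=v_1/100,\qquad\gamma:=n^{-1/3}/\log n.$$
Define the event
$$B_n:=\big\{\|Z_t-v_1t\,\mathbf e_{\varphi_n}\|\le\eta n\ \text{ and }\ |\ell_{\varphi_n}(Z_t)|\le\eta\gamma n\ \text{ for all }t\le Ln\big\}.$$
Theorem 2.2 will follow from the next result, which says that at each scale the walk has a fixed chance of bending.

**Proposition 5.1.** *For all large $n$, $\mathbb P[B_n\mid\mathcal F_n]\le2/3$ a.s.*

The idea is to compare $Z$ with a wedge walk whose bisector lies slightly to one side of $Z_n$. The comparison breaks down at harmful proposals, of which there are $O(\gamma^2n)$ on average. We repair it each time by giving the wedge walk two altered steps. These are spread out enough that each repair costs only $O(\gamma\log n)$ in relative entropy. Since $\gamma^3n\log n\to0$, the wedge walk remains almost symmetric.

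Until Proposition 5.1 is proved we condition on $\mathcal F_n$, and all estimates are uniform in this conditioning. We measure angles so that $\varphi_n=3\gamma/4$, and use the order $\preceq$ with $(\alpha,\beta)=(0,\gamma)$. Let
$$\sigma:=2n\wedge\min\{t\ge n:b_t\le\gamma\},\qquad T:=Ln\wedge\min\{t\ge n:\varphi_t\notin[0,\gamma]\text{ or }\|Z_t\|<2/\gamma\}.$$

Suppose that $B_n$ occurs and $n$ is large. Then $\varphi_t\in(0,\gamma)$ on $[n,Ln]$, and $T=Ln$. For $t\le Ln$, both $\ell_{\gamma/2}(Z_t)$ and $-\ell_\gamma(Z_t)$ are within $5\eta\gamma n/4$ of $v_1t\sin(\gamma/4)$. Hence
$$\min\{\ell_{\gamma/2}(Z_t-Z_s),\,-\ell_\gamma(Z_t-Z_s)\}\ge v_1\gamma n/5\qquad(s\ge0,\ s+n\le t\le Ln).\tag{5.1}$$
In particular, the maximum of $-\ell_\gamma(Z_t)$ over $[0,2n]$ is attained after time $n$. By (3.1), it follows that $b_\sigma\le\gamma$ on $B_n$.

### 5.2 The coupling

The $(0,\gamma)$-wedge walk rejects every proposal in $-\mathcal W(0,\gamma)$. Call the other proposals *letters*; their directions are uniform on $(\gamma-\pi,\pi)$. Let $\nu$ be the law of a *word* made of independent letters, whose length is $j$ with probability $2^{-j}$, $j\ge1$.

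From time $\sigma$ on, we divide the proposals received by $Z$ into *rounds*, each of which produces a word. This does not affect the evolution of $Z$. In a round, each letter is appended to the current word, and a fair coin then decides whether the round ends. Other proposals are not recorded.

There is one exception. Suppose that at some time $t<T$ we have $[a_t,b_t]\subseteq[0,\pi]$, and $Z$ accepts a proposal with argument $\theta_1\ge\pi$. As $a_t\le\gamma$, we have $\theta_1<\pi+\gamma$, so this proposal is not a letter. We then call the round *exceptional*. We wait for the next accepted step of $Z$, with argument $\theta_2$ say, append two letters $\mathbf e_{\theta'},\mathbf e_{\theta''}$ defined below, and end the round.

In this situation $b_{t+1}\ge\pi$ and $a_{t+1}\le\varphi_{t+1}\le2\gamma$. So $\theta_2$ is uniform on a subinterval of $(0,\pi+2\gamma)$ of length at least $\pi$. Say that the round *fails* if $\theta_2$ is within $2\gamma$ of $0$, $\pi/2$ or $\pi$. This has conditional probability at most $4\gamma$, and in this case we append two independent uniform letters. Otherwise
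$$h:=\sin\theta_1+\sin\theta_2\in\big[\tfrac13\sin\theta_2,\ \sin\theta_2\big].$$
We then take an independent uniform variable $U$ on $(0,1)$, and set
$$\theta':=\pi-\arcsin(Uh),\qquad\theta'':=\pi-\arcsin((1-U)h).$$

Let $\tau$ be the time at which the $n$th round ends. Feed the first $n$ words, letter by letter, to a $(0,\gamma)$-wedge walk, and let $Y$ be its final position. Let $H$ be the number of the proposals $\xi_{n+1},\dots,\xi_{Ln}$ that lie in $\pm\mathcal W(0,\gamma)$.

**Lemma 5.1.** *Suppose that $b_\sigma\le\gamma$, that $\tau\le T$, and that none of the first $n$ rounds fails. Then*
$$\ell_{\gamma/2}(Z_\tau-Z_\sigma)\le\ell_{\gamma/2}(Y)+\gamma H.$$

**Proof.** We show inductively that the two states remain ordered. They are ordered at time $\sigma$. For $t<T$ we have $a_t\le\gamma$ and $b_t\ge0$. Omitting a non-letter has the same effect on the wedge walk as offering it. So Lemma 3.2 deals with every proposal that is not harmful, and the error terms in (3.5) add up to at most $\gamma H$.

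A harmful proposal requires $a_t>0$. Then (3.4) gives $a'=0$ and $b_t\le b'\le\pi$, so the proposal triggers the exception. Put
$$z:=\mathbf e_{\theta_1}+\mathbf e_{\theta_2},\qquad z':=\mathbf e_{\theta'}+\mathbf e_{\theta''}.$$
Both have second coordinate $h>0$. By concavity of $x\mapsto\sqrt{1-x^2}$,
$$\cos\theta'+\cos\theta''\le-1-\sqrt{1-h^2}\le-1-|\cos\theta_2|\le\cos\theta_1+\cos\theta_2 .$$
So $z'-z$ is a non-negative multiple of $\mathbf e_\pi$, and
$$\ell_\mu(z)\le\ell_\mu(z')\qquad(0\le\mu\le\pi).\tag{5.2}$$

The wedge walk accepts both letters, and its interval stays in $[0,\pi]$ by (3.2). After its two steps, the set of $Z$ is the convex hull of $(A_t+z)\cup\{\mathbf e_{\theta_2},0\}$, which lies in the upper half-plane. Its interval contains $\theta_2$, so it lies in $[0,\pi]$ by (3.1).

For any state with interval in $[0,\pi]$, we have $P=0$ on $(-\infty,0]$, $Q=0$ on $[\pi,\infty)$, and $Q(\mu)=\sup_A\ell_\mu$ on $[0,\pi]$. It therefore remains to compare the new values of $Q$ and $Q'$ for $\mu\in[\gamma,\pi]$. For such $\mu$ we have $\ell_\mu(\mathbf e_{\theta_1})\ge0$, so $\ell_\mu(\mathbf e_{\theta_2})\le\ell_\mu(z)$. Using (5.2),
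$$Q_{\rm new}(\mu)=\max\{Q(\mu)+\ell_\mu(z),0\}\le\max\{Q'(\mu)+\ell_\mu(z'),0\}\le Q'_{\rm new}(\mu).$$
So the order is restored. The case $\mu=\gamma/2$ of (5.2) compares the displacements. ∎

### 5.3 Entropy estimates

**Lemma 5.2.** *The expected number of exceptional rounds is at most $C\gamma^2n$.*

**Proof.** Let $J$ be the number of times $t\in[n,T)$ with $[a_t,b_t]\subseteq[0,\pi]$. At such a time, $\ell_0(Z_t)$ equals its running maximum and lies in $[0,\gamma Ln]$. The next step raises this maximum by $\max\{\ell_0(\xi_{t+1}),0\}$, which has mean $1/\pi$. These increases add up to at most $\gamma Ln+1$, so $\mathbb EJ\le\pi(\gamma Ln+1)$. Each of these times triggers the exception with conditional probability at most $\gamma/(2\pi)$. ∎

**Lemma 5.3.** *The total variation distance between the law of the first $n$ words and $\nu^{\otimes n}$ tends to $0$.*

**Proof.** Condition on everything before the $i$th round. Let $\nu_i$ be the conditional law of its word, and $p_i$ the conditional probability that it is exceptional. Let $\omega$ be the word that the round would produce without the exception rule; it has law $\nu$. Then
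$$\frac{d\nu_i}{d\nu}=1-g+f,$$
where $g(w):=\mathbb P[\text{exceptional}\mid\omega=w]$, and $f$ is the density of the word produced on the exceptional event. We bound $g$ and $f$ in $L^2(\nu)$.

An exception requires a non-letter. Each letter is preceded by a run of non-letters, which is non-empty with probability $\gamma/(2\pi)$, independently of $\omega$. So $g(w)\le\gamma|w|$, where $|w|$ is the length of $w$. Also $g\le1$ and $\int g\,d\nu=p_i$. Splitting at $|w|=2\log_2n$ gives
$$\int g^2\,d\nu\le C\gamma p_i\log n+2n^{-2}.\tag{5.3}$$

Next fix the history up to and including the step $\theta_1$. On the event of no failure, $\sin\theta_2$ and $|\cos\theta_2|$ are functions of $h$, and $h$ has density at most $C/|\cos\theta_2|$. So $(Uh,(1-U)h)$ has density at most $C/(h|\cos\theta_2|)$. The map $(\theta',\theta'')\mapsto(\sin\theta',\sin\theta'')$ has Jacobian at most $1$ in absolute value, so the same bound holds for the density of $(\theta',\theta'')$.

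The integral of the square of a density is the expected value of that density at the sampled point. A failure contributes only a bounded density. Hence the density $\chi$ of the appended pair, relative to two uniform letters, satisfies
$$\|\chi\|_2^2\le C+C\int_{2\gamma}^{\pi/2-2\gamma}\frac{d\theta}{\sin\theta\cos\theta}\le C\log n.$$
By convexity, the same bound holds for mixtures of such densities.

Let $w$ be a string of $j\ge0$ letters. Given that $\omega$ begins with $w$ and is longer than $w$, let $r(w)$ be the probability that the exception occurs after exactly $j$ letters. This requires the next proposal to be a non-letter, so $r(w)\le\gamma$. Let $\chi_w$ be the density of the appended pair on this event. Since $\nu$ gives weight $2^{-j-2}$ to length $j+2$,
$$f(w,\theta',\theta'')=4r(w)\chi_w(\theta',\theta''),\qquad p_i=\sum_{j\ge0}2^{-j}\int r(w)\,dw,$$
where $dw$ is the law of $j$ uniform letters. Therefore
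$$\int f^2\,d\nu=4\sum_{j\ge0}2^{-j}\int r(w)^2\|\chi_w\|_2^2\,dw\le C\gamma p_i\log n.\tag{5.4}$$

The relative entropy of $\nu_i$ with respect to $\nu$ is at most $\int(f-g)^2d\nu$, which is at most the sum of (5.3) and (5.4). By the chain rule, convexity, and Lemma 5.2, the relative entropy of the first $n$ words with respect to $\nu^{\otimes n}$ is at most
$$C\gamma\log n\sum_{i=1}^n\mathbb Ep_i+\frac2n\le C\gamma^3n\log n+\frac2n\longrightarrow0.$$
Pinsker's inequality completes the proof. ∎

### 5.4 Proof of Theorem 2.2

**Proof of Proposition 5.1.** Each round uses at least one proposal, so $\tau\ge\sigma+n$. By (5.1) and Lemma 5.1, on $B_n$ at least one of the following occurs:

1. $\tau>Ln$;
2. one of the first $n$ rounds fails;
3. $H\ge v_1n/5$;
4. $\ell_{\gamma/2}(Y)>0$.

A round uses on average at most $2/(1-\gamma/(2\pi))+2\le5$ proposals. Since $\sigma\le2n$, Markov's inequality bounds the probability of the first event by $1/10$. The second has probability $O(\gamma^3n)=o(1)$, by Lemma 5.2. The third has probability $O(\gamma)$, since $\mathbb EH\le\gamma Ln$.

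Under $\nu^{\otimes n}$, reflection in the bisector of the wedge preserves the law of the words and reverses the sign of $\ell_{\gamma/2}(Y)$. By Lemma 5.3, the fourth event therefore has probability at most $1/2+o(1)$. The total is $3/5+o(1)$, which is less than $2/3$ for large $n$. ∎

**Proof of Theorem 2.2.** We have $B_{L^j}\in\mathcal F_{L^{j+1}}$. Let $r:=\lceil5\log k\rceil$. By Proposition 5.1, for large $k$,
$$\mathbb P\Big[\bigcap_{j=k-r}^{k-1}B_{L^j}\Big]\le(2/3)^r\le k^{-2}.$$
By Borel–Cantelli, a.s. for every large $N$ there is an $n$ with $N(\log N)^{-C}\le n\le N/L$ for which $B_n$ does not occur.

By (4.4) and (4.6), the first condition in $B_n$ holds for all large $n$. So $|\ell_{\varphi_n}(Z_t)|>\eta\gamma n$ for some $t\le Ln$. The triangle with vertices $0,Z_n,Z_t$ then has area at least $c\gamma n^2$ and diameter at most $Ln$. Any strip containing it has width at least
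$$c\gamma n=c\,n^{2/3}/\log n\ge N^{2/3}(\log N)^{-C}.$$
This triangle lies in $\operatorname{conv}\{Z_0,\dots,Z_N\}$. Finally, each $K_m$ equals $\operatorname{conv}\{Z_0,\dots,Z_N\}$ for some $N\ge m$, which proves the theorem. ∎
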